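\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{corl}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmq}[thm]{Remark}
\newtheorem{pb}[thm]{Problem}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathcal Z}
\newcommand{\kk}{\mathbf k}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\sh}{\mathsf{sh}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\noninv}{noninv}
\DeclareMathOperator{\tr}{tr}

\title{Eigenvalues and mixing profile of\\ symmetrized shuffling operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The symmetrized shuffling operator $\nu_k$ takes $k$ cards out of a deck of $n$ and puts them back at random. Its eigenvalues were found by Nadia Lafreni\`ere. We extend her theorem to wreath products, including the hyperoctahedral group, and bound every eigenvalue by a sharp product formula.

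We then determine the total variation distance to uniformity up to an error $o(1)$, uniformly in $k$ and in the number of shuffles. It equals $\frac12\E|\Z_T-1|$ for an explicit $T$, where $\Z_T$ is the partition function of the continuum directed random polymer. This proves a conjecture of Bernstein on the mixing time of $\nu_k$. For $k=1$ it gives the limit profile of the random-to-random shuffle. For a single shuffle it settles a problem of Pinsky: the number of increasing subsequences of length $m$ in a random permutation obeys a law of large numbers if and only if $m=o(n^{2/5})$.

\medskip\noindent\textbf{Keywords:} card shuffling, eigenvalues, symmetrized shuffling operators, wreath products, cutoff, limit profile, increasing subsequences, KPZ equation
\end{abstract}

\section*{Introduction}

A friend opens a new pack of cards, shuffles it for a while and spreads it on the table. Could you tell that it started out sorted? Your chances depend on how long the shuffling lasted, and for many shuffles they collapse abruptly. This is the cutoff phenomenon, which Persi Diaconis and Mehrdad Shahshahani established for random transpositions \cite{DiSh}. A finer question asks for the shape of the collapse, called the limit profile. For transpositions it was found by Lucas Teyssier \cite{Te}.

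This paper is about the shuffle $\nu_k$ that moves $k$ random cards to random places, introduced by Victor Reiner, Franco Saliola and Volkmar Welker \cite{RSW}. Anton Dieker and Saliola computed the eigenvalues of $\nu_1$, the random-to-random shuffle \cite{DS}. Nadia Lafreni\`ere gave a recursion for the eigenvalues of every $\nu_k$ \cite{La}. Sarah Brauner, Patricia Commins, Darij Grinberg and Saliola later put them in closed form, deformed them to the Hecke algebra and identified the second largest one \cite{BCGS}.

Less is known about mixing. Megan Bernstein and Evita Nestoridi \cite{BN}, with a lower bound of Eliran Subag \cite{Su}, proved that $\nu_1$ has a cutoff at $\frac34n\log n-\frac14n\log\log n$. Nestoridi asked for its limit profile \cite[Open Question 18]{Ne}. Samira Arfaee and Bryan Wong proved a cutoff for the Hecke deformation of $\nu_1$ at fixed $q>1$ \cite{AW}. For $k>1$, a conjecture of Bernstein is recorded in \cite[\S3.4.4]{La}, and the question is listed as open in \cite{BCGS}.

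We prove two main results.
\begin{enumerate}
\item Lafreni\`ere's theorem extends to cards that carry a colour, or that may be turned face up, as suggested in the conclusion of \cite{La}. All the eigenvalues obey a sharp product bound (Theorem~\ref{thm:eig}).
\item The distance to uniformity after \emph{any} succession of these shuffles is asymptotically a single function of a single explicit parameter (Theorem~\ref{thm:profile}). This function comes from the Kardar--Parisi--Zhang (KPZ) equation.
\end{enumerate}
Section~\ref{sec:prelim} introduces the objects. The results and their consequences are stated in Section~\ref{sec:results}, and the two theorems are proved in Section~\ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

We write $[n]=\{1,\dots,n\}$ and $(x)_k=x(x-1)\cdots(x-k+1)$.

\subsection{Shuffling operators}

Fix an integer $g\ge1$. A \emph{deck} is an ordering of the cards $1,\dots,n$ in which each card shows one of the colours $0,\dots,g-1$. The $g^nn!$ decks are the elements of a wreath product $G\wr S_n$ with $|G|=g$. We get the symmetric group for $g=1$ and the hyperoctahedral group for $g=2$.

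One step of the Markov chain $P_k$ removes a uniformly chosen set of $k$ cards, which we say are \emph{picked}. It gives each of them an independent uniform colour and reinserts them one at a time at uniform positions. We set
\[
\nu_k=k!\binom nk^2P_k .
\]
For $g=1$ this is the operator of \cite{RSW,La}. In that case the coefficient of a permutation $\sigma$ in $\nu_k(\mathrm{Id})$ is $\noninv_{n-k}(\sigma)$, the number of its increasing subsequences of length $n-k$.

\subsection{Diagrams}

The box in row $i$ and column $j$ of a diagram has \emph{diagonal index} $j-i$. A skew diagram $\lambda/\mu$ is a \emph{horizontal strip} if it has at most one box in each column. Its diagonal indices are then distinct. We write $f^{\lambda/\mu}$ for the number of standard tableaux of shape $\lambda/\mu$, which is $0$ unless $\mu\subseteq\lambda$. For $u\ge0$, let
\begin{equation}\label{eq:d}
d_u^\mu=\sum_{i=0}^{|\mu|}(-1)^i\,(|\mu|+u-i)_u\,f^{\mu/(1^i)} .
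\end{equation}
For $u=0$ this is the number of desarrangement tableaux of shape $\mu$, which appears in \cite{DS,La}.

\subsection{Distance to uniformity}

Let $\kk=(k_1,\dots,k_t)$ be a non-empty sequence in $[n-1]$. Start from the sorted deck with all colours $0$, and apply $P_{k_1},\dots,P_{k_t}$. We write $\E_\kk$ for expectation under the resulting law and $\E_0$ for expectation under the uniform law. Let $L$ be the density of the first law with respect to the second. The total variation distance between them is
\[
D_n(\kk)=\tfrac12\,\E_0|L-1| .
\]
Relabelling the cards and permuting the colours of each card are symmetries of the chain, so the starting deck does not matter. We attach three numbers to $\kk$:
\begin{equation}\label{eq:param}
p=\prod_{i=1}^t\frac{n-k_i}{n},\qquad
\tau=\sum_{i=1}^t\Big(\frac1{n-k_i}-\frac1n\Big),\qquad
T=T_n(\kk)=\frac{g^2n^2p^4}{2\tau}.
\end{equation}
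The first is the probability that a given card is never picked.

\subsection{The continuum polymer}

Let $B$ be a standard Brownian bridge on $[0,1]$. For $s$ in $\Delta_r=\{0<s_1<\dots<s_r<1\}$, let $\rho_r(s,\cdot)$ be the density of $(B_{s_1},\dots,B_{s_r})$. Let $\xi$ be white noise on $[0,1]\times\R$, so that $\xi(\varphi)$ is a centred Gaussian variable of variance $\|\varphi\|_2^2$.

Let $\mathcal I_r$ be the iterated Wiener--It\^o integral on $L^2(\Delta_r\times\R^r)$. The maps $\mathcal I_r$ are isometries with orthogonal ranges, and $e^{\xi(\varphi)-\|\varphi\|_2^2/2}=\sum_{r\ge0}\mathcal I_r(\varphi^{\otimes r})$. If $\varphi_i$ is supported in $I_i\times\R$ for disjoint intervals $I_1<\dots<I_r$, then
\begin{equation}\label{eq:ito}
\mathcal I_r(\varphi_1\otimes\dots\otimes\varphi_r)=\xi(\varphi_1)\cdots\xi(\varphi_r).
\end{equation}
See \cite[Chapter 7]{JaG} for these facts. For $T\ge0$, define
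\[
\Z_T=1+\sum_{r\ge1}T^{r/4}\,\mathcal I_r(\rho_r),\qquad \Phi(T)=\tfrac12\,\E|\Z_T-1| .
\]
The variable $\Z_T$ is nonnegative with mean $1$. It is the normalized partition function of the continuum directed random polymer of Alberts, Khanin and Quastel \cite{AKQ}. It has the law of $\sqrt{2\pi T}\,Z(T,0)$, where $Z$ solves the stochastic heat equation $\partial_tZ=\frac12\partial_x^2Z+Z\dot W$ started from $\delta_0$. Thus $\log Z$ solves the KPZ equation. An exact formula for the law of $\Z_T$ is known \cite{ACQ,SS}, but we only need the following standard facts.

\begin{lem}\label{lem:polymer}
We have $\E\Z_T^2=1+\sqrt T\int_0^\infty e^{\sqrt Tx-x^2}dx$. The function $\Phi$ is continuous, $\Phi(0)=0$, and $\Phi(T)\to1$ as $T\to\infty$.
\end{lem}

\begin{proof}
With $s_0=0$ and $s_{r+1}=1$, Gaussian integration gives
$\int\rho_r(s,z)^2dz=2\sqrt\pi\prod_{i=0}^r(4\pi(s_{i+1}-s_i))^{-1/2}$. By Dirichlet's integral and the duplication formula,
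\[
\|\rho_r\|_2^2=\frac{\sqrt\pi}{2^r\,\Gamma(\frac{r+1}2)}=\frac{\Gamma(r/2)}{2\,(r-1)!}=\int_0^\infty\frac{x^{r-1}}{(r-1)!}\,e^{-x^2}dx .
\]
Summing over $r$ gives the second moment. It also shows that $T\mapsto\Z_T$ is continuous in $L^2$.

Let $\varphi$ be the indicator of $[0,1]\times[-\frac12,\frac12]$. The time $\Lambda=\int_0^1\varphi(s,B_s)\,ds$ is almost surely positive. Pairing the two expansions gives $\E[\Z_Te^{-\xi(\varphi)}]=e^{1/2}\,\E e^{-T^{1/4}\Lambda}$. By Cauchy--Schwarz,
\[
1-\Phi(T)=\E\min(\Z_T,1)\le\E\sqrt{\Z_T}\le\big(e\,\E e^{-T^{1/4}\Lambda}\big)^{1/2}\longrightarrow0.\qedhere
\]
\end{proof}

\section{Eigenvalues and mixing of the operators $\nu_k$}\label{sec:results}

\subsection{Eigenvalues}

\begin{thm}\label{thm:eig}
For every $g\ge1$, the operators $\nu_0,\dots,\nu_n$ commute. They have a common eigenbasis labelled by horizontal strips $\lambda/\mu$ with $|\lambda|\le n$. If $|\lambda|=n-u$, the strip $\lambda/\mu$ labels
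\[
\binom nu(g-1)^u\,f^\lambda\,d_u^\mu
\]
vectors. If its diagonal indices are $c_1<\dots<c_s$, the eigenvalue of $\nu_k$ on these vectors is the nonnegative integer
\begin{equation}\label{eq:eig}
v_k(\lambda/\mu)=\sum_{1\le i_1<\dots<i_k\le s}\ \prod_{l=1}^k\big(n-s+1+i_l-l+c_{i_l}\big).
\end{equation}
Moreover,
\begin{equation}\label{eq:bound}
v_k(\lambda/\mu)\le k!\binom sk\binom{n+\lambda_1-s}{k}.
\end{equation}
For $1\le k\le s$, equality holds if and only if the strip lies in the first row.
\end{thm}

When $g=1$ only $u=0$ occurs, and we recover the main theorem of \cite{La}. There an eigenvalue is indexed by a standard tableau of shape $\lambda$, whose type is our $s$. The closed form for $g=1$, and the product in \eqref{eq:bound} as the eigenvalue of a hook, are due to Brauner, Commins, Grinberg and Saliola \cite{BCGS}. The inequality for $g=k=1$ is due to Bernstein and Nestoridi \cite{BN}. In general it implies the bound $\binom sk(n+\lambda_1-s)^k$ conjectured in \cite[\S3.4.4]{La}.

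\begin{ex}
Take three cards that can be turned over, so $n=3$ and $g=2$. Of the $48$ eigenvectors, $29$ are killed by $\nu_1$, $\nu_2$ and $\nu_3$. The others are as follows.
\[
\begin{array}{c|ccc|ccc|c}
\lambda/\mu&(3)/\emptyset&(2,1)/(1^2)&(1^3)/(1^2)&(2)/\emptyset&(2)/(1)&(1^2)/(1)&(1)/\emptyset\\\hline
v_1,v_2,v_3&9,18,6&4,0,0&1,0,0&6,6,0&4,0,0&2,0,0&3,0,0\\
\text{multiplicity}&1&2&1&3&3&3&6
\end{array}
\]
The traces are $72$, $36$ and $6$. This agrees with the diagonal entries of $\nu_k$, which equal $\binom3k2^{-k}$.
\end{ex}

\subsection{The mixing profile}

\begin{thm}\label{thm:profile}
Fix $g\ge1$. Then
\[
\lim_{n\to\infty}\ \sup_{\kk}\ \big|D_n(\kk)-\Phi(T_n(\kk))\big|=0,
\]
where the supremum is over all non-empty finite sequences in $[n-1]$. Moreover, if $\kk$ depends on $n$ and $T_n(\kk)\to T_0<\infty$, then under the uniform law $L$ converges in distribution to $\Z_{T_0}$, and $\E_0L^2\to\E\Z_{T_0}^2$.
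\end{thm}

The following picture is not part of the proof, but it explains the answer. Plot the final position of each card against its initial position. About $np$ cards were never picked. They lie along a random curve, which differs from the diagonal by $n\sqrt{2\tau}$ times a Brownian bridge. The other cards near the diagonal look like white noise. The likelihood of a Brownian curve hidden in white noise is a polymer partition function.

A different law from the KPZ class, the GOE Tracy--Widom law, is the profile of the biased adjacent transposition shuffle \cite{Zh}.

\subsection{Decks with repeated cards}

\begin{thm}\label{thm:words}
Split $[n]$ into intervals of at most $\sqrt n$ integers, and suppose that the labels in each interval cannot be told apart. Then Theorem~\ref{thm:profile} also holds for the resulting chain on words, started from the sorted deck, with the same $T_n(\kk)$.
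\end{thm}

Forgetting labels cannot increase the distance to uniformity, so the sorted deck is asymptotically a worst starting point.

\subsection{Consequences of Theorem~\ref{thm:profile}}

\paragraph{Mixing time.} Write $D_n(k;t)$ for the distance after $t$ steps of $P_k$.

\begin{corl}\label{cor:mix}
Let $k=k(n)\in[n-1]$, and let $n\to\infty$.
\begin{enumerate}[label=(\roman*)]
\item For every such $k$, we have $D_n\big(k;\lceil\frac3{4k}n\log n\rceil\big)\to0$.
\item If $n-k=n^{1-o(1)}$, there is a cutoff at $t^*=\frac34\log n\big/\log\frac n{n-k}$. That is, for $t\sim\alpha t^*$ the distance tends to $1$ if $0<\alpha<1$ and to $0$ if $\alpha>1$.
\item If $k=o(n)$, $c\in\R$ and $t=\big(\frac34\log n-\frac14\log\log n+c+o(1)\big)\big/\log\frac n{n-k}$, then
\[
D_n(k;t)\longrightarrow\Phi\big(\tfrac23\,g^2e^{-4c}\big).
\]
\item If $t$ is fixed and $n-k\sim\alpha\,n^{(4t-2)/(4t+1)}$ with $\alpha>0$, then $D_n(k;t)\to\Phi\big(g^2\alpha^{4t+1}/(2t)\big)$.
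\end{enumerate}
\end{corl}

\begin{proof}
We have $T=g^2n^3p^4/(2n\tau)$, with $p=(1-k/n)^t$ and $n\tau=tk/(n-k)$. Also
\[
\log\frac1p\le n\tau\le\frac n{n-k}\log\frac1p .
\]
In (i), $p\le n^{-3/4}$, so $T\le2g^2/(3\log n)$. In (ii), $n\tau=n^{o(1)}$, so $T=n^{3-3\alpha+o(1)}$. In (iii), $n\tau\sim\frac34\log n$ and $n^3p^4\sim e^{-4c}\log n$. In (iv), $T\sim g^2n^{2-4t}(n-k)^{4t+1}/(2t)$. Now apply Theorem~\ref{thm:profile} and Lemma~\ref{lem:polymer}.
\end{proof}

Part (i) proves Bernstein's conjecture, without its hypothesis that $k$ is small. Part (iii) with $k=g=1$ answers Nestoridi's question: after $\frac34n\log n-\frac14n\log\log n+cn$ random-to-random shuffles, the distance tends to $\Phi(\frac23e^{-4c})$.

\paragraph{Increasing subsequences.} Let $\sigma$ be uniform in $S_n$, and put
\[
R_{n,m}=\frac{\noninv_m(\sigma)}{\E_0\noninv_m}.
\]
Ross Pinsky proved that $R_{n,m}\to1$ in probability when $m=o(n^{2/5})$ \cite{P1}, and that this fails when $m/n^{4/9}\to\infty$ \cite{P2}. He asked for the critical exponent. The problem is still described as open in \cite[\S2.1]{OS}.

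\begin{corl}\label{cor:pinsky}
Let $m=m(n)\in[n-1]$. If $m/n^{2/5}\to\alpha\in[0,\infty)$, then $R_{n,m}$ converges in distribution to $\Z_{\alpha^5/2}$. If $m/n^{2/5}\to\infty$, then $R_{n,m}\to0$ in probability. In particular, $R_{n,m}\to1$ in probability if and only if $m=o(n^{2/5})$.
\end{corl}

\begin{proof}
For $g=1$ and $\kk=(n-m)$, we have $L=R_{n,m}$ and $T=m^5/(2n(n-m))$. If $T$ has a finite limit, Theorem~\ref{thm:profile} gives the limit law. If $T\to\infty$, it gives $\E_0\min(L,1)=1-D_n(\kk)\to0$. For the last claim, pass to subsequences and note that $\Z_T$ has positive variance when $T>0$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

The proof has four steps.
\begin{enumerate}[label=(\textsf{\Alph*})]
\item We decompose the algebra of words under a general linear group, allowing some letters to be frozen. This gives Theorem~\ref{thm:eig} (\S\ref{ss:words} and \S\ref{ss:eig}).
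\item The eigenvalues show that $\E_0L^2$ is asymptotically at most $\E\Z_T^2$ (\S\ref{ss:second}).
\item We compute the correlation of $L$ with signed counts of cards near their initial positions. An exact cancellation removes every card that has been picked (\S\ref{ss:unpicked} and \S\ref{ss:counts}).
\item These correlations use up all of the second moment, which identifies $L$ (\S\ref{ss:end}).
\end{enumerate}
Step (\textsf B) follows the plan used in \cite{BN} for $\nu_1$, but it needs the exact constant. The idea of counting cards near their initial positions is Subag's \cite{Su}. Step (\textsf D) is in the spirit of small subgraph conditioning \cite{Ja}, and a related step is used for the Rudvalis shuffle in \cite{Ji}.

\subsection{The algebra of words}\label{ss:words}

Let $A$ be a finite alphabet, and let $F$ be a disjoint set of $u$ \emph{frozen} letters. Let $W_N$ be the complex span of the words of length $N$ on $A\cup F$ that contain each frozen letter exactly once. The words form an orthonormal basis.

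For $a,b\in A$, the operator $\sh_a$ inserts $a$ in all possible ways. Its adjoint $\partial_a$ deletes one $a$ in all possible ways, and $\theta_{a,b}$ replaces one $a$ by $b$ in all possible ways. On $W_N$ we have
\begin{align}
[\sh_a,\sh_b]&=[\partial_a,\partial_b]=0,&[\partial_b,\sh_a]&=\theta_{b,a}+(N+1)\delta_{a,b},\label{eq:rel1}\\
[\theta_{b,c},\sh_a]&=\delta_{a,b}\sh_c,&[\partial_a,\theta_{b,c}]&=\delta_{a,c}\,\partial_b.\label{eq:rel2}
\end{align}
These identities hold for words on any alphabet; see \cite[Lemma 36]{DS} and \cite[\S4.1]{La}. The last one is the adjoint of the one before it. For $\mathbf b\in A^k$, write $\sh_{\mathbf b}=\sh_{b_1}\cdots\sh_{b_k}$ and $\partial_{\mathbf b}=\partial_{b_k}\cdots\partial_{b_1}$. Define
\[
\nu_k=\frac1{k!}\sum_{\mathbf b\in A^k}\sh_{\mathbf b}\partial_{\mathbf b}.
\]
This operator shuffles without ever picking a frozen letter.

Let $V=\C^A$. The group $GL(V)$ acts letter by letter and fixes the frozen letters. The matrix unit $E_{ab}$ of its Lie algebra acts as $\theta_{b,a}$. By \eqref{eq:rel2}, $\nu_k$ commutes with this action, and the map
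\[
\sh\colon V\otimes W_{N-1}\to W_N,\qquad a\otimes x\mapsto\sh_ax,
\]
is equivariant. On $V\otimes W_{N-1}$, put $\Omega=\sum_{a,b}E_{ba}\otimes E_{ab}$, so that $\Omega(a\otimes x)=\sum_bb\otimes\theta_{b,a}x$.

Without frozen letters, the next lemma is Lafreni\`ere's commutation rule \cite[\S4.1]{La}.

\begin{lem}\label{lem:key}
For $k\ge1$, on $V\otimes W_{N-1}$,
\[
\nu_k\circ\sh=\sh\circ\big(1\otimes\nu_k+(N+1-k+\Omega)(1\otimes\nu_{k-1})\big).
\]
\end{lem}

\begin{proof}
Move $\sh_a$ to the left in $\partial_{\mathbf b}\sh_a$. By \eqref{eq:rel1}, passing $\partial_{b_i}$ creates a term in which $\partial_{b_i}$ is replaced by $\theta_{b_i,a}+(N-i+1)\delta_{a,b_i}$. Now move this $\theta_{b_i,a}$ to the far right. By \eqref{eq:rel2}, passing $\partial_{b_l}$ with $l<i$ creates $-\delta_{a,b_l}\partial_{\mathbf b\setminus l}$, where $\mathbf b\setminus l$ omits the $l$th entry. The total coefficient of $\delta_{a,b_l}\partial_{\mathbf b\setminus l}$ is therefore $(N-l+1)-(k-l)$, and
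\[
\partial_{\mathbf b}\sh_a=\sh_a\partial_{\mathbf b}+\sum_{i=1}^k\partial_{\mathbf b\setminus i}\big(\theta_{b_i,a}+(N+1-k)\delta_{a,b_i}\big).
\]
Multiply on the left by $\sh_{\mathbf b}/k!$ and sum over $\mathbf b$. This gives
\[
\nu_k\sh_a=\sh_a\nu_k+\sum_{b\in A}\sh_b\,\nu_{k-1}\big(\theta_{b,a}+(N+1-k)\delta_{a,b}\big),
\]
and $\nu_{k-1}$ commutes with $\theta_{b,a}$.
\end{proof}

Let $K_N\subseteq W_N$ be the common kernel of the operators $\partial_a$. For $u=0$, decompositions like the next one appear in \cite{RSW,DS}.

\begin{lem}\label{lem:dec}
The map $a_1\cdots a_s\otimes x\mapsto\sh_{a_1}\cdots\sh_{a_s}x$ is an isomorphism of $GL(V)$-modules
\[
\bigoplus_{s\ge0}\Sym^sV\otimes K_{N-s}\ \longrightarrow\ W_N .
\]
\end{lem}

\begin{proof}
The map is well defined and equivariant. It is onto by induction on $N$, because the orthogonal complement of $K_N$ is $\sum_a\sh_aW_{N-1}$.

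It remains to find some linear injection between the same two spaces. Order $A$, write each monomial as a sorted word $\mathbf a$, and send $\mathbf a\otimes x$ to the concatenation $\mathbf a\cdot x$. Suppose that $\sum_{\mathbf a}\mathbf a\cdot x_{\mathbf a}=0$, and choose a longest $\mathbf a$ with $x_{\mathbf a}\ne0$. Each $\partial_a$ is a derivation for concatenation and kills every $x_{\mathbf a'}$. Applying $\partial_{\mathbf a}$ therefore leaves only a positive multiple of $x_{\mathbf a}$, which is a contradiction.
\end{proof}

\subsection{From words to eigenvalues}\label{ss:eig}

Let $V_\lambda$ be the irreducible polynomial $GL(V)$-module of shape $\lambda$. We use three classical facts \cite{FH}.
\begin{itemize}
\item By Pieri's rule, $\Sym^sV\otimes V_\mu$ is the sum, without multiplicities, of the $V_\lambda$ for which $\lambda/\mu$ is a horizontal strip of size $s$.
\item If $|\lambda|=\dim V$, the weight space of $V_\lambda$ of weight $(1,\dots,1)$ has dimension $f^\lambda$.
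\item The Casimir element $\sum E_{ab}E_{ba}$ acts on $V_\lambda$ by $|\lambda|\dim V$ plus twice the sum of the diagonal indices of $\lambda$. Hence $\Omega$ acts on $V_\lambda\subseteq V\otimes V_\kappa$ by the diagonal index of the box $\lambda/\kappa$.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:eig}]
\emph{Colours become frozen letters.} The span of the decks is $\C S_n\otimes(\C^g)^{\otimes n}$, where the $a$th factor $\C^g$ records the colour of card $a$. On this space
\[
\nu_k=\sum_{S\subseteq[n],\ |S|=k}\sh_S\partial_S\otimes\Pi_S,
\]
where $\Pi_S$ averages the colours of the cards in $S$. In particular $\nu_k$ is symmetric.

Choose an orthonormal basis $e_0,\dots,e_{g-1}$ of $\C^g$ with $e_0$ constant. The subspace $\C S_n\otimes e_{i_1}\otimes\dots\otimes e_{i_n}$ is invariant. On it, the only surviving terms are those with $S$ disjoint from $F=\{a:i_a\ne0\}$. This subspace is thus the weight space of $W_n$ of weight $(1,\dots,1)$, for $A=[n]\setminus F$, with the operator $\nu_k$ of \S\ref{ss:words}. There are $\binom nu(g-1)^u$ such subspaces with $|F|=u$. Since $\dim V=n-u$, none of the diagrams below has too many rows.

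\emph{Multiplicities.} Write $\mathsf h_i$ and $\mathsf e_i$ for the complete and elementary symmetric functions. For $N\ge u$, the character of $W_N$ is $(N)_u\mathsf h_1^{N-u}$. By Lemma~\ref{lem:dec}, the character of $K_N$ is then
\[
\sum_{i=0}^{N-u}(-1)^i(N-i)_u\,\mathsf e_i\,\mathsf h_1^{N-u-i}.
\]
So $V_\mu$ occurs $d_u^\mu$ times in $K_{|\mu|+u}$.

Fix one copy $U\subseteq K_\ell$, where $\ell=|\mu|+u$. The image $U^{(s)}$ of $\Sym^sV\otimes U$ in $W_{\ell+s}$ is a direct sum of modules $U_\lambda\cong V_\lambda$, one for each horizontal strip $\lambda/\mu$ of size $s$. By Lemma~\ref{lem:dec}, $W_n$ is a direct sum of such modules. Taking weight spaces gives the stated multiplicities, once we know that $\nu_k$ is a scalar on each $U_\lambda$.

\emph{Eigenvalues.} Let $\mathcal E_k(c_1,\dots,c_s)$ be the right side of \eqref{eq:eig}, with $n-s$ replaced by $\ell$ and the $c_i$ regarded as variables. Set $\mathcal E_0=1$ and $\mathcal E_{-1}=0$. Separating the terms with $i_k=s$ gives, for $N=\ell+s$,
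\begin{equation}\label{eq:rec}
\mathcal E_k(c_1,\dots,c_s)=\mathcal E_k(c_1,\dots,c_{s-1})+(N+1-k+c_s)\,\mathcal E_{k-1}(c_1,\dots,c_{s-1}).
\end{equation}
Applying this twice gives
\[
\mathcal E_k+(2N+1-2k+c_{s-1}+c_s)\,\mathcal E_{k-1}+(N+1-k+c_{s-1})(N+1-k+c_s)\,\mathcal E_{k-2},
\]
where each $\mathcal E$ is evaluated at $c_1,\dots,c_{s-2}$. This is symmetric in $c_{s-1}$ and $c_s$. By induction on $s$, $\mathcal E_k$ is a symmetric polynomial.

We show by induction on $s$ that $\nu_k$ acts on $U_\lambda$ as $\mathcal E_k$ evaluated at the diagonal indices of $\lambda/\mu$. For $s=0$, the operator $\nu_k$ kills $U$ when $k\ge1$. For $s>0$, the map $\sh\colon V\otimes U^{(s-1)}\to U^{(s)}$ is onto. Since $U^{(s)}$ has no multiplicities, $U_\lambda$ is the image of the component $V_\lambda$ of some $V\otimes U_\kappa$. On that component $\Omega$ is the diagonal index of $\lambda/\kappa$. Lemma~\ref{lem:key}, the recursion \eqref{eq:rec} and the symmetry of $\mathcal E_k$ complete the induction. This proves \eqref{eq:eig} and commutativity.

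\emph{The bound.} A horizontal strip over $\mu$ lies in the first $|\mu|+1$ rows, so $c_i\ge-|\mu|\ge-\ell$. Every factor in \eqref{eq:eig} is therefore a positive integer. For $1\le k\le s$, increasing any $c_i$ strictly increases the sum.

Put $j=\lambda_1-s\ge0$. The $c_i$ are distinct and at most $\lambda_1-1$, so $c_i\le j+i-1$. Equality holds for all $i$ exactly when the strip lies in the first row. Finally, with $M=\ell+j$,
\[
\mathcal E_k(j,j+1,\dots,j+s-1)=\binom sk(M+s)_k .
\]
This follows from \eqref{eq:rec} by induction on $s$, using
$(s-k)(M+s-k)+k(M+2s-k)=s(M+s)$. Since $M+s=n+\lambda_1-s$, we obtain \eqref{eq:bound}.
\end{proof}

\begin{rmq}
There is also a non-recursive reason for commutativity, something asked for in \cite{La,BCGS}. Add an index $\ast$ to $A$. On $W_N$, set $E_{a\ast}=\sh_a$, $E_{\ast a}=-\partial_a$ and $E_{\ast\ast}=-(N+1)$. Then \eqref{eq:rel1} and \eqref{eq:rel2} say that $\bigoplus_NW_N$ is a representation of $\mathfrak{gl}_{|A|+1}$. The $\nu_k$ come from the centralizer of $\mathfrak{gl}_{|A|}$ in $U(\mathfrak{gl}_{|A|+1})$. This centralizer is commutative, because restriction from $\mathfrak{gl}_{|A|+1}$ to $\mathfrak{gl}_{|A|}$ has no multiplicities.
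\end{rmq}

\subsection{The second moment}\label{ss:second}

Say that an eigenvector labelled $\lambda/\mu$ has \emph{level} $r=n-\lambda_1$ and \emph{depth} $j=\lambda_1-|\lambda/\mu|$. Put $P_\kk=P_{k_1}\cdots P_{k_t}$.

\begin{lem}\label{lem:count}
\begin{enumerate}[label=(\roman*)]
\item On an eigenvector of level $r\ge1$ and depth $j$, the eigenvalue of $P_\kk$ lies in $[0,\,p^re^{-\tau j^2}]$.
\item At most $(gn)^r\binom{r+j}r$ basis vectors have level $r$ and depth at most $j$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The strip has size $s=n-r-j$. The eigenvalue of $P_k$ is $0$ if $k>s$. Otherwise, by \eqref{eq:bound}, it is at most
\[
\frac{(s)_k\,(n+j)_k}{(n)_k^2}
=\prod_{N=n-k+1}^n\Big(1-\frac rN\Big)\Big(1-\frac{j(j+r)}{N(N-r)}\Big)
\le\prod_{N=n-k+1}^n\Big(1-\frac1N\Big)^re^{-j^2/(N(N-1))}.
\]
The last product telescopes to $(\frac{n-k}n)^r\exp\big(-j^2(\frac1{n-k}-\frac1n)\big)$. Multiply over $k_1,\dots,k_t$.

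(ii) We may assume that $s=n-r-j\ge0$. Fix $u\le r$ and $\lambda\vdash n-u$ with $\lambda_1=n-r$. Let $\bar\lambda\vdash r-u$ be $\lambda$ without its first row. The sum of $d_u^\mu$ over the strips $\lambda/\mu$ of size at least $s$ is the multiplicity of $V_\lambda$ in $\bigoplus_{s'\ge s}\Sym^{s'}V\otimes K_{n-s'}$. By Lemma~\ref{lem:dec}, this module is a quotient of $\Sym^sV\otimes W_{r+j}$. The sum is therefore at most $(r+j)_u\,f^{\lambda/(s)}$.

Choosing the entries outside the first row gives
\[
f^{\lambda/(s)}\le\binom{r+j-u}{r-u}f^{\bar\lambda},\qquad f^\lambda\le\binom{n-u}{r-u}f^{\bar\lambda}.
\]
Since $\sum_{\bar\lambda}(f^{\bar\lambda})^2\le(r-u)!$, the number of basis vectors is at most
\[
\sum_{u=0}^r\binom nu(g-1)^u\binom{n-u}{r-u}(r+j)_r=g^r\,(n)_r\binom{r+j}r.\qedhere
\]
\end{proof}

From now on $\kk$ depends on $n$, and limits are taken as $n\to\infty$, possibly along a subsequence. Put
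\[
\varepsilon=gnp^2=\sqrt{2\tau T},\qquad w=n\sqrt{2\tau}.
\]

\begin{lem}\label{lem:scales}
If $T$ is bounded, then $n\tau\to\infty$ and $\varepsilon\to0$. If $T\to T_0\in(0,\infty)$, then also $\tau\to0$, $w/n\to0$ and $w/\sqrt n\to\infty$.
\end{lem}

\begin{proof}
We have $1/p=\prod_i\big(1+n(\frac1{n-k_i}-\frac1n)\big)$, so $n\tau\le1/p\le e^{n\tau}$. The upper bound gives $2n\tau T\ge n^3e^{-4n\tau}$, which forces $n\tau\to\infty$. The lower bound gives $\varepsilon\le g/(n\tau^2)$. Multiplying by $\varepsilon^4=4\tau^2T^2$ gives $\varepsilon^5\le4gT^2/n\to0$. The remaining claims follow from $\tau=\varepsilon^2/(2T)$.
\end{proof}

\begin{lem}\label{lem:second}
If $T\to T_0<\infty$, then $\limsup\E_0L^2\le\E\Z_{T_0}^2$.
\end{lem}

\begin{proof}
The matrix $P_\kk$ is symmetric, and all starting decks are equivalent. Hence $\E_0L^2=\tr(P_\kk^2)$. Level $0$ contains only the constant vector.

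For $r\ge1$, we have $\binom{r+j}r=\sum_{i\le j}\binom{r+i-1}i$, and $e^{-2\tau j^2}$ decreases with $j$. Lemma~\ref{lem:count} and summation by parts give, once $\varepsilon<1$,
\[
\E_0L^2-1\le\sum_{r\ge1}\varepsilon^r\sum_{j\ge0}\binom{r+j-1}je^{-2\tau j^2}
=\frac\varepsilon{1-\varepsilon}\sum_{j\ge0}\frac{e^{-2\tau j^2}}{(1-\varepsilon)^j}.
\]
Let $h=\sqrt{2\tau}$ and $b=-\log(1-\varepsilon)/h$. Since $\varepsilon=h\sqrt T\to0$, we have $b\to\sqrt{T_0}$. The last sum adds the values of the unimodal function $e^{bx-x^2}$ at the points $jh$. It is at most the maximum of this function plus $1/h$ times its integral. Thus
\[
\E_0L^2-1\le\frac1{1-\varepsilon}\Big(\varepsilon\,e^{b^2/4}+\sqrt T\int_0^\infty e^{bx-x^2}dx\Big),
\]
and Lemma~\ref{lem:polymer} concludes the proof.
\end{proof}

\subsection{The cards that were never picked}\label{ss:unpicked}

Let $\sigma(x)$ be the final position of card $x$. Let $\eta_x$ be the indicator that its final colour is $0$. We track $r$ cards $x_1<\dots<x_r$, and let $\mathcal N$ be the event that none of them is ever picked.

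A picked card is not independent of the others, since its removal and insertion displace them. Nevertheless, its contribution to the following expectations is exactly zero.

\begin{lem}\label{lem:cancel}
Let $J_1<\dots<J_r$ be disjoint intervals of $[n]$. Let $\chi_i$ be a real function supported in $J_i$ with $\sum_y\chi_i(y)=0$. Then
\[
\E_\kk\prod_{i=1}^r\chi_i(\sigma(x_i))\,\eta_{x_i}=\E_\kk\Big[\one_{\mathcal N}\prod_{i=1}^r\chi_i(\sigma(x_i))\Big].
\]
\end{lem}

\begin{proof}
Record a deck as a word on $\{0,1,\dots,r\}$, writing $i$ for card $x_i$ and $0$ for every untracked card. Let $[y]$ be the word of length $n$ with the letter $i$ in position $y_i$ for each $i\in[r]$, and put
\[
v=\sum_{y\in J_1\times\dots\times J_r}\chi_1(y_1)\cdots\chi_r(y_r)\,[y].
\]
Call a vector \emph{balanced} if it is killed by $\partial_i$ and $\theta_{i,0}$ for every $i\in[r]$. The intervals are ordered, so neither $\partial_i[y]$ nor $\theta_{i,0}[y]$ depends on $y_i\in J_i$. Hence $v$ is balanced. By \eqref{eq:rel1} and \eqref{eq:rel2},
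\[
[\partial_i,\sh_0]=\theta_{i,0},\qquad[\theta_{i,0},\sh_0]=0,\qquad[\partial_i,\partial_0]=0,\qquad[\theta_{i,0},\partial_0]=-\partial_i.
\]
So $\sh_0$ and $\partial_0$ send balanced vectors to balanced vectors.

Condition on which tracked cards are picked at each step. The colours of the tracked cards are then independent of their positions. A step of $P_k$ that picks the set $S\subseteq[r]$ acts on the law of the word by a multiple of $\sh_S\sh_0^{k-|S|}\partial_0^{k-|S|}\partial_S$.

Suppose that some tracked card is picked, and consider the last step at which this happens. The conditional law of the final word has the form $Q\sh_iv'$, where $i\in[r]$, $v'$ is some vector, and $Q$ is a product of copies of $\sh_0$ and $\partial_0$. The conditional expectation of $\prod_l\chi_l(\sigma(x_l))$ is therefore
\[
\langle Q\sh_iv',v\rangle=\langle v',\partial_iQ^*v\rangle=0,
\]
because $Q^*v$ is balanced. On $\mathcal N$, every $\eta_{x_i}$ equals $1$.
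\end{proof}

\begin{lem}\label{lem:bridge}
Suppose that $T\to T_0\in(0,\infty)$. Fix $r$, and suppose that $x_i/n\to s_i$ with $s\in\Delta_r$. The probability of $\mathcal N$ does not depend on the $x_i$ and is $(1+o(1))p^r$. Conditionally on $\mathcal N$,
\[
\Big(\frac{\sigma(x_i)-x_i}{w}\Big)_{i\le r}\longrightarrow(B_{s_i})_{i\le r}\quad\text{in distribution.}
\]
\end{lem}

\begin{proof}
Put $m_i=n-k_i$ and $\delta=\tau+1/n$. Then $1/m_i\le\delta$ for all $i$, and $\delta=o(\sqrt\tau)$ by Lemma~\ref{lem:scales}. The probability of $\mathcal N$ is
\[
\prod_{i=1}^t\prod_{l=0}^{r-1}\frac{m_i-l}{n-l}
=p^r\prod_{i=1}^t\prod_{l=0}^{r-1}\Big(1-\frac{l\,(1/m_i-1/n)}{1-l/n}\Big)=p^r(1+O(\tau)).
\]

Given $\mathcal N$, a step of $P_k$ consists of $2k$ moves. There are $k$ removals of a uniform untracked card, followed by $k$ uniform insertions. If the deck currently has $N$ cards and the $i$th tracked card is in position $y_i$, set $z_i=y_i/(N+1)$.

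Consider a move between the sizes $N-1$ and $N$. Let $\zeta_i$ be the indicator that it takes place before the $i$th tracked card. The increment of $z_i$ and the conditional mean of $\zeta_i$ given the past are as follows.
\[
\begin{array}{c|c|c}
&\text{increment of }z_i&\text{mean of }\zeta_i\\\hline
\text{removal}&(z_i-\zeta_i)/N&(y_i-i)/(N-r)=z_i+O(1/N)\\
\text{insertion}&(\zeta_i-z_i)/(N+1)&z_i
\end{array}
\]
Also $\zeta_i\zeta_l=\zeta_i$ for $i\le l$. So each increment is at most $\delta$ in absolute value, and its conditional mean is $O(N^{-2})$. For $i\le l$, the conditional covariance of the increments of $z_i$ and $z_l$ is
\[
z_i(1-z_l)\,N^{-2}+O(N^{-3}).
\]

The sum of $N^{-2}$ over all moves is $2\sum_i\sum_{N=m_i+1}^nN^{-2}=2\tau(1+O(\delta))$. The total drift is thus $O(\tau)=o(\sqrt\tau)$. By Doob's inequality, the largest value of $|z_i-s_i|$ during the process tends to $0$ in probability.

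Divide the martingale part of $z$ by $\sqrt{2\tau}$. Its increments are uniformly $o(1)$, and its summed conditional covariances tend in probability to $s_i(1-s_l)$ for $i\le l$. These are the covariances of the Brownian bridge. The martingale central limit theorem \cite[Corollary 3.1]{HH}, applied to linear combinations of the coordinates, finishes the proof.
\end{proof}

\subsection{Counting cards near the diagonal}\label{ss:counts}

In this subsection $T\to T_0\in(0,\infty)$. To treat Theorems~\ref{thm:profile} and~\ref{thm:words} together, let $\bar x$ be the smallest label that cannot be told apart from $x$. Thus $\bar x=x$ for distinct cards, and in all cases $|x-\bar x|\le\sqrt n=o(w)$.

A \emph{test function} is a function $\varphi(s,z)=\one_I(s)\,\psi(z)$, where $I\subset(0,1)$ is a compact interval and $\psi=\Psi'$ for some real $\Psi\in C_c^\infty(\R)$. For integers $y$, let
\[
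\psi^{(n)}(y)=w\big(\Psi((y+1)/w)-\Psi(y/w)\big)=\psi(y/w)+O(1/w).
\]
This function vanishes outside $|y|\le Cw$, and its values sum to exactly $0$. Define
\[
X_n(\varphi)=\sqrt{g/w}\ \sum_{x:\ \bar x/n\in I}\psi^{(n)}\big(\sigma(x)-\bar x\big)\,\eta_x .
\]
The next lemma is a form of Hoeffding's combinatorial central limit theorem \cite{Ho}.

\begin{lem}\label{lem:noise}
Under the uniform law, any finite family of variables $X_n(\varphi)$ converges to the corresponding family $\xi(\varphi)$, in distribution and with all joint moments.
\end{lem}

\begin{proof}
It suffices to treat the moments of a real linear combination $X$ of these variables. Let $\varphi$ be the same combination of the test functions. Then $X=\sqrt{g/w}\sum_xH(x,\sigma(x))\,\eta_x$, where $H$ is bounded and vanishes unless $|y-x|=O(w)$. For large $n$ we have $\sum_{y\in[n]}H(x,y)=0$ for every $x$. Moreover $(nw)^{-1}\sum_{x,y}H(x,y)^2\to\|\varphi\|_2^2$.

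Expand $X^q$ and group equal indices. Summing over the set partitions $\mathcal P$ of $[q]$, we get
\[
\E_0X^q=\Big(\frac gw\Big)^{q/2}\sum_{\mathcal P}\frac{g^{-|\mathcal P|}}{(n)_{|\mathcal P|}}\sum_{(x_C)\text{ distinct}}\ \sum_{(y_C)\text{ distinct}}\ \prod_{C\in\mathcal P}H(x_C,y_C)^{|C|}.
\]
Remove the condition that the $y_C$ be distinct by M\"obius inversion. This gives one term for each partition $\mathcal P'$ coarser than or equal to $\mathcal P$, in which $y$ is constant on the blocks of $\mathcal P'$ and otherwise free. The coefficient is $1$ when $\mathcal P'=\mathcal P$.

If $\mathcal P'$ has a singleton block, the term vanishes because the rows of $H$ sum to $0$. Otherwise $|\mathcal P'|\le q/2$. There are $n^{|\mathcal P'|}$ choices of $y$, and then $O(w^{|\mathcal P|})$ choices of $x$ that contribute. The term is therefore
\[
O\Big(w^{|\mathcal P'|-q/2}\,(w/n)^{|\mathcal P|-|\mathcal P'|}\Big).
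\]
It tends to $0$ unless $\mathcal P=\mathcal P'$ is a perfect matching. Each perfect matching contributes $\|\varphi\|_2^q+o(1)$. These are the moments of $\xi(\varphi)$.
\end{proof}

\begin{lem}\label{lem:signal}
Let $\varphi_i=\one_{I_i}\otimes\psi_i$ be test functions whose intervals $I_1<\dots<I_r$ are disjoint. Then
\[
\E_0\big[L\,X_n(\varphi_1)\cdots X_n(\varphi_r)\big]\longrightarrow\E\big[\Z_{T_0}\,\xi(\varphi_1)\cdots\xi(\varphi_r)\big].
\]
\end{lem}

\begin{proof}
The left side is $\E_\kk\prod_iX_n(\varphi_i)$. Expand it as a sum over $x_1,\dots,x_r$. Since $w=o(n)$, for large $n$ the functions $\chi_i(y)=\psi_i^{(n)}(y-\bar x_i)$ satisfy the hypotheses of Lemma~\ref{lem:cancel} in every term. Using also the probability of $\mathcal N$ from Lemma~\ref{lem:bridge}, the left side equals
\[
(1+o(1))\Big(\frac{gn^2p^2}w\Big)^{r/2}\,\frac1{n^r}\sum_{x:\ \bar x_i/n\in I_i}\E_\kk\Big[\prod_i\psi_i^{(n)}\big(\sigma(x_i)-\bar x_i\big)\ \Big|\ \mathcal N\Big].
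\]
Here $gn^2p^2/w=\sqrt T$. By Lemma~\ref{lem:bridge} and bounded convergence, the limit is
\[
T_0^{r/4}\int_{I_1\times\dots\times I_r}\E\prod_i\psi_i(B_{s_i})\,ds=T_0^{r/4}\,\big\langle\rho_r,\varphi_1\otimes\dots\otimes\varphi_r\big\rangle.
\]
By \eqref{eq:ito}, this is the right side.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:profile} and~\ref{thm:words}}\label{ss:end}

Let $\bar L$ be the density of the deck as it is seen, with repeated cards identified. It is a conditional expectation of $L$ under the uniform law, and $\bar L=L$ for distinct cards. By passing to subsequences, it suffices to treat sequences along which $T\to T_0\in[0,\infty]$.

\paragraph{If $T_0=0$.} Lemma~\ref{lem:second} gives $\E_0(\bar L-1)^2\le\E_0L^2-1\to0$, which proves every claim.

\paragraph{If $0<T_0<\infty$.} The functions $\Psi'$ are dense in $L^2(\R)$, because a function orthogonal to all of them is constant and hence zero. So the tensors $\varphi_1\otimes\dots\otimes\varphi_r$ of Lemma~\ref{lem:signal} span a dense subspace of $L^2(\Delta_r\times\R^r)$.

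Let $\gamma>0$. By \eqref{eq:ito}, there is a finite linear combination $Y$ of the constant $1$ and of products $\xi(\varphi_1)\cdots\xi(\varphi_r)$ of this kind such that $\E(\Z_{T_0}-Y)^2\le\gamma$. Let $Y_n$ be the same expression with $X_n$ in place of $\xi$. Lemmas~\ref{lem:second}, \ref{lem:signal} and~\ref{lem:noise} control the three terms of $\E_0(L-Y_n)^2$, and give
\[
\limsup\E_0(L-Y_n)^2\le\E\Z_{T_0}^2-2\,\E[\Z_{T_0}Y]+\E Y^2\le\gamma .
\]
Since $Y_n$ depends only on the deck as it is seen, the same bound holds with $\bar L$ in place of $L$.

By Lemma~\ref{lem:noise}, $Y_n\to Y$ in distribution. As $\gamma$ is arbitrary, $\bar L\to\Z_{T_0}$ in distribution. Fatou's lemma and Lemma~\ref{lem:second} then give $\E_0\bar L^2\to\E\Z_{T_0}^2$. In particular $\bar L$ is uniformly integrable, so $\frac12\E_0|\bar L-1|\to\Phi(T_0)$.

\paragraph{If $T_0=\infty$.} Fix $T_1\in(0,\infty)$, and append entries equal to $1$ to $\kk$. Each new entry multiplies $p$ by $1-1/n$ and adds $1/(n(n-1))$ to $\tau$, so $T$ decreases to $0$. Stop as soon as $T\le T_1$.

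At that point $n\tau\to\infty$ by Lemma~\ref{lem:scales}, so the last entry changed $T$ by a factor $1+o(1)$. The longer sequences therefore have $T\to T_1$, and their distance to uniformity tends to $\Phi(T_1)$. Further shuffling cannot increase the distance. Hence the distance for $\kk$ has lower limit at least $\Phi(T_1)$. Letting $T_1\to\infty$ and using Lemma~\ref{lem:polymer} shows that it tends to $1$. \qed

\section*{Conclusion}

The spectrum of the operators $\nu_k$ is now known on every wreath product $G\wr S_n$ with $G$ finite, and their mixing profile is known for every $k$. Three questions remain beyond the arguments given here.

The last step of the proof uses density, and so gives no rate of convergence.
\begin{pb}
Bound the error in Theorem~\ref{thm:profile} explicitly.
\end{pb}

Our test statistics need the number of colours to be fixed and the blocks of identical cards to be short.
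\begin{pb}
Find the profile when $g$ grows with $n$, or when a card may have many more than $\sqrt n$ copies.
\end{pb}

We have not treated the Hecke deformation of \cite{BCGS}, whose mixing for $k=1$ and fixed $q>1$ is quite different \cite{AW}.
\begin{pb}
Find the profile of the deformed operators, in particular when $q\to1$ as $n\to\infty$.
\end{pb}

\end{document}
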